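\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{myremark}{\par\smallskip$\triangleleft$ Remark:}{$\triangleright$\par\smallskip}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ol}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bs}{\mathbf{s}}

\title{Finite-Gap Asymptotics for the Defocusing Davey-Stewartson II Equation in the Semiclassical Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Semiclassical solutions of the defocusing Davey-Stewartson II equation develop regions of rapid oscillation, and Whitham theory predicts that the oscillations are slowly modulated finite-gap waves. We prove this for real-analytic data $A\ee^{\ii S/\epsilon}$, under a nonresonance condition that is automatic when $S=0$. The data are not modified, and the Gaussian is included. At every time $t\neq0$, in measure with respect to position, the solution viewed on the space-time scale $\epsilon$ approaches a torus of finite-gap waves. The spectral curve comes from a generalized eikonal problem. We show that it has finite genus at every point and that it obeys the Whitham equations. We also obtain an asymptotic formula for the reflection coefficient that remains valid where the eikonal problem has no classical solution. The phase shifts of the waves are not determined.
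\end{abstract}
\maketitle

\section{Introduction}
We study the limit $\epsilon\downarrow0$ of the solution $q=q^\epsilon(x,y,t)$ of the defocusing Davey-Stewartson II (DS-II) equation
\begin{equation}
\ii\epsilon q_t+\epsilon^2(q_{xx}-q_{yy})+2Wq=0,\qquad W_{xx}+W_{yy}=(|q|^2)_{yy}-(|q|^2)_{xx},
\label{eq:DSII}
\end{equation}
with $W$ decaying at infinity and with initial data
\begin{equation}
q^\epsilon(x,y,0)=q_0(x,y):=A(x,y)\ee^{\ii S(x,y)/\epsilon}.
\label{eq:data}
\end{equation}
This problem is globally well-posed \cite{Perry,NRT}. Let $\mathsf b:=\frac12(S_x\,\dd y-S_y\,\dd x)$, and call the extremals of $\int (A\,\dd s-\mathsf b)$ \emph{rays}, where $s$ is arclength. We assume throughout:
\begin{itemize}
\item[(H1)] $A>0$ and $S$ are real-valued, real-analytic Schwartz functions.
\item[(H2)] No simple closed ray satisfies $|\oint\mathsf b|=\oint A\,\dd s$.
\end{itemize}
Condition (H2) holds whenever $|\nabla S|<2A$, and in particular when $S=0$.

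\subsection{Dispersive shock waves}
Computations by Klein and Roidot \cite{KR} for the Gaussian $A=\ee^{-x^2-y^2}$, $S=0$, show oscillations of wavelength $O(\epsilon)$ appearing after a finite time in lens-shaped regions. In one space dimension such oscillations are well understood. For the Korteweg-de Vries equation, Lax and Levermore \cite{LL} found the weak limit, and Deift, Venakides and Zhou \cite{DVZ} showed, using WKB scattering data, that the oscillations are finite-gap waves. Their parameters solve the Whitham equations of \cite{FFM}, and finiteness of the genus is tied to analyticity \cite{DKM}.

Assainova, Klein, McLaughlin and Miller \cite{AKMM} began the corresponding program for \eqref{eq:DSII}. They introduced a formal WKB method for the direct spectral transform, based on a complex eikonal problem that they solved for large spectral parameter. They expected reflection to be caused by the singularities of the eikonal, and they set the goal of an asymptotic formula for the reflection coefficient. Large spectral parameters were studied further in \cite{KSS}. For the evolution, Carles and Gallo \cite{CG} justified the WKB approximation for analytic data and short times. Whitham equations in $2+1$ dimensions have been derived formally, in general by Krichever \cite{Krichever} and for periodic Davey-Stewartson waves in \cite{BCLR}. For the KP-II equation, Quastel and Rodriguez \cite{QR} recently obtained weak limits for all times; as they point out, these do not determine the waveform or the wavelength. Our aim is to determine both for DS-II.

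\subsection{The direct spectral transform}
We regard $q_0$ as a function of $\zeta\in\C$, and $\del,\delbar$ refer to $\zeta$. For a polynomial $\Phi(\zeta)$, the Dirac system
\begin{equation}
\epsilon\delbar\psi_1=\tfrac12q_0\psi_2,\qquad\epsilon\del\psi_2=\tfrac12\ol q_0\psi_1
\label{eq:Dirac}
\end{equation}
has a unique solution with $\ee^{-\Phi/\epsilon}(\psi_1,\ol\psi_2)\to(1,0)$ as $\zeta\to\infty$. It defines a number $R^\epsilon[\Phi]$ by
\[
\ee^{-\Phi/\epsilon}\ol\psi_2=\tfrac12R^\epsilon[\Phi]\zeta^{-1}+O(|\zeta|^{-2}).
\]
The reflection coefficient of \cite{AKMM} is $R^\epsilon[k\zeta]$. More generally, $k\mapsto R^\epsilon[\Phi+k\zeta]$ is the reflection coefficient of the Schwartz potential $q_0\ee^{-2\ii\im\Phi/\epsilon}$. Thus the standard theory \cite{BC,Perry} applies. In particular, the solution depends smoothly on $\Phi$, and if $k$ is the coefficient of $\zeta$ in $\Phi$, then
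\begin{equation}
\epsilon\delbar_k(\psi_1,\psi_2)=\tfrac12\ol{R^\epsilon[\Phi]}\,(\ol\psi_2,\ol\psi_1).
\label{eq:dbar-k}
\end{equation}
We will not need the inverse transform. Pseudoconformal symmetry and the scattering theorem of \cite{NRT} give (see Section~\ref{sec:proofs})
\begin{equation}
q^\epsilon(\bs)=\frac{R^\epsilon[\Phi_\bs]}{4|t|},\qquad\Phi_\bs(\zeta):=\frac{(\zeta-x-\ii y)^2}{8\ii t},\qquad\bs=(x,y,t),\quad t\ne0.
\label{eq:lens}
\end{equation}

\subsection{Finite-gap waves}
A \emph{circle domain} $\Sigma$ is the complement in the Riemann sphere of $n$ disjoint closed disks $|\eta-\eta_j|\le r_j$, where $0\le n<\infty$ and $r_j>0$. Let $C_j$ be the boundary circles, and set $\mathsf n:=(\eta-\eta_j)/r_j$ on $C_j$. For each $\chi\in\mathbb T^n=(\R/2\pi\mathbb Z)^n$ there is a unique pair of functions $w_1,w_2$ holomorphic on $\ol\Sigma$ with
\begin{equation}
w_2=\ee^{\ii\chi_j}\,\ol{\mathsf nw_1}\ \text{ on }C_j,\qquad w_1(\infty)=1,\quad w_2(\infty)=0
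\label{eq:model}
\end{equation}
(Lemma~\ref{lem:model}). We define
\[
\mathcal R_\Sigma(\chi):=2\lim_{\eta\to\infty}\eta\,w_2(\eta).
\]
For $n=0$ we have $\mathcal R_\Sigma=0$, and for $n=1$ we have $\mathcal R_\Sigma=2r_1\ee^{\ii\chi_1}$.

\begin{myremark}
The pair $(w_1,\ol w_2)$ is a Szeg\H o kernel of the Schottky double of $\Sigma$, a real curve of genus $n-1$. Hence $\mathcal R_\Sigma$ is a quotient of theta functions times an exponential \cite{Fay}. With phases that move linearly as in \eqref{eq:main} below, it is a finite-gap solution of DS-II \cite{Malanyuk,Kalla}. These facts explain our terminology and are not used in the proofs.
\end{myremark}

\subsection{Results and outline of the paper}
Let $\Phi$ have degree $d\ge1$. Put $a:=\frac12A$ and $\beta:=\frac\ii2\delbar S$, and for a function $f$ write
\[
X:=\del f+\ol\beta,\qquad Y:=\delbar f+\beta.
\]
The eikonal equation of \cite{AKMM} is $XY=a^2$. We replace it by the \emph{generalized eikonal problem} for $f\in W^{1,2}_{\mathrm{loc}}$:
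\begin{equation}
Y=\begin{cases}a^2/X,&|X|>a,\\ \ol X,&|X|\le a,\end{cases}\qquad\qquad f=\Phi-\tfrac\ii2S+\delbar^{-1}Y,
\label{eq:eikonal}
\end{equation}
where $\delbar^{-1}$ is the solid Cauchy transform. The first relation is a first-order form of the variational problem of Magnanini and Talenti \cite{MT}.

\begin{theorem}
\label{thm:curve}
The problem \eqref{eq:eikonal} has a solution. The function $u=\im f$ is the same for all solutions, it is $C^1$, and $\{\nabla u=0\}$ is compact. On the unbounded component $\Omega=\Omega(\Phi)$ of $\{\nabla u\neq0\}$ all solutions coincide and are smooth, and $\lambda:=a/X$ satisfies $|\lambda|<1$. The domain $\Omega$ is finitely connected. There is a unique diffeomorphism $\eta$ of $\Omega$ onto a circle domain $\Sigma(\Phi)$ with finitely many points removed such that
\[
\mathsf L\eta:=(\delbar+\lambda^2\del)\eta=0,\qquad\eta=\zeta+O(|\zeta|^{-1}).
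\]
\end{theorem}

We call a function on $\Omega$ \emph{holomorphic} if it is annihilated by $\mathsf L$, that is, if it is holomorphic in $\eta$. For a polynomial $p$, let $\mathcal U_p$ be the holomorphic function on $\ol\Sigma\setminus\{\infty\}$ with $\mathcal U_p=p(\zeta)+O(|\zeta|^{-1})$ whose imaginary part is constant on each $C_j$. These constants form a vector $\varpi(p)\in\R^n$, which is real-linear in $p$.

\begin{theorem}
\label{thm:Whitham}
Let $\Phi$ have fixed degree and depend smoothly on a parameter $\bs$ in an open subset of $\R^N$. For almost every $\bs$ we have $\del_{s_i}f=\mathcal U_i:=\mathcal U_{\del_{s_i}\Phi}$ on $\Omega$. Consequently $\del_{s_j}\mathcal U_i=\del_{s_i}\mathcal U_j$ at fixed $\zeta$, in the sense of distributions.
\end{theorem}

For the family $\Phi_\bs$ these are the Whitham equations, written in terms of normalized abelian integrals as in \cite{FFM,Krichever}.

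In the next two theorems, convergence \emph{in measure} means that every sequence $\epsilon\downarrow0$ has a subsequence along which convergence holds almost everywhere.

\begin{theorem}
\label{thm:R}
Let $\Phi=\Phi_0+k\zeta$, where $\Phi_0$ is zero or a polynomial of degree at least two. There are phases $\chi^\epsilon(k)\in\mathbb T^{n(k)}$ such that for every bounded set of polynomials $p$ of degree at most $d$,
\[
\sup_p\left|R^\epsilon[\Phi+\epsilon p]-\mathcal R_{\Sigma(\Phi)}\bigl(\chi^\epsilon(k)-2\varpi(p)\bigr)\right|\to0
\]
in measure with respect to $k\in\C$.
\end{theorem}

The case $\Phi_0=0$ is an asymptotic formula for the reflection coefficient on the whole $k$-plane. The quadratic case gives our main result.

\begin{theorem}
\label{thm:main}
Fix any $t\neq0$. There are phases $\chi^\epsilon(\bs)\in\mathbb T^{n(\bs)}$ such that for every $L$, the solution of \eqref{eq:DSII}--\eqref{eq:data} satisfies
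\begin{equation}
\sup_{\xi\in\R^3,\ |\xi|\le L}\left|q^\epsilon(\bs+\epsilon\xi)-\frac1{4|t|}\mathcal R_{\Sigma(\Phi_\bs)}\Bigl(\chi^\epsilon(\bs)-2\varpi(\xi\cdot\nabla_\bs\Phi_\bs)\Bigr)\right|\to0
\label{eq:main}
\end{equation}
in measure with respect to $(x,y)\in\R^2$.
\end{theorem}

\begin{corollary}
\label{cor:weak}
Fix $t\neq0$. In measure, $q^\epsilon\to0$ where $n=0$, and $|q^\epsilon|\to r_1/(2|t|)$ where $n=1$. Let $h$ be continuous. On any bounded measurable set where the $n$ vectors $(\varpi_j(\del_x\Phi_\bs),\varpi_j(\del_y\Phi_\bs))$ are rationally independent, $h(q^\epsilon)$ converges weakly to the mean of $h(\mathcal R_\Sigma/(4|t|))$ over $\mathbb T^n$.
\end{corollary}

Some comments:
\begin{itemize}
\item No assumption is made on the free boundary $\del\Omega$ or on the number of phases. The genus, waveform, wavevectors and frequencies in \eqref{eq:main} are all determined by the $\epsilon$-independent problem \eqref{eq:eikonal}.
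\item We do not compute the phases $\chi^\epsilon$, we give no rate of convergence, and we do not describe the transition layers where $n$ changes. Nor do we compute $n(\bs)$ for particular data.
\end{itemize}

In Section~\ref{sec:WKB} we show that the WKB method is accurate locally, wherever the limiting eikonal is elliptic. In Section~\ref{sec:eikonal} we prove Theorem~\ref{thm:curve} by viewing $\Omega$ as a holomorphic curve in the space of complex rays, with boundary on the real rays. Section~\ref{sec:Whitham} contains the proof of Theorem~\ref{thm:Whitham}. In Section~\ref{sec:R} we derive the boundary condition in \eqref{eq:model} from an identity averaged over $k$, so that no local analysis at turning points is needed.

\section{WKB Method for the Dirac System}
\label{sec:WKB}
\subsection{Scalar formulation and limit eikonals}
Put $(\varphi_1,\varphi_2):=\ee^{-\ii S/(2\epsilon)}(\psi_1,\ol\psi_2)$. For $c\in\C$, the function $v_c:=c\varphi_1+\ol c\varphi_2$ solves
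\begin{equation}
(\epsilon\delbar+\beta)v=a\ol v.
\label{eq:Vekua}
\end{equation}
By the similarity principle of Bers and Vekua, $v_c$ has no zeros if $c\neq0$, and
\begin{equation}
F_c:=\epsilon\log v_c=\epsilon\log c+\Phi-\tfrac\ii2S+\delbar^{-1}(a\ol v_c/v_c).
\label{eq:similarity}
\end{equation}
Indeed, $v_c$ divided by the exponential of $\epsilon^{-1}$ times the right-hand side is entire and tends to $1$. It follows that $|\varphi_2|<|\varphi_1|$ and that $\epsilon\log\varphi_1$ is the mean of $F_c-\epsilon\log c$ over $|c|=1$.

Given a zero-free solution $v=\ee^{F/\epsilon}$ of \eqref{eq:Vekua} and a function $\lambda$ with $|\lambda|<1$, define $V=\ee^{G/\epsilon}$ by $v=V+\ol{\lambda V}$. Explicitly,
\[
G=F+\epsilon\log\frac{1-\ol\lambda\,\ol v/v}{1-|\lambda|^2}.
\]
With $E:=\ol V/V$, the equation \eqref{eq:Vekua} becomes
\begin{equation}
\delbar G+\beta-a\lambda+E\cdot\ol{\lambda(\del G+\ol\beta)-a+\epsilon\del\lambda}=0.
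\label{eq:G}
\end{equation}

We now allow arbitrary smooth coefficients $a>0$ and $\beta$. A \emph{limit eikonal} is a locally uniform limit of functions $F_j=\epsilon_j\log v_j$, where $\epsilon_j\to0$ and the $v_j$ are zero-free solutions of \eqref{eq:Vekua} whose coefficients converge smoothly to $a,\beta$. By \emph{rescaling} we mean the symmetry
\[
F\mapsto\frac{F(\zeta_0+r\zeta)}{rM},\qquad(\epsilon,a,\beta)\mapsto\left(\frac{\epsilon}{rM},\frac aM,\frac\beta M\right),
\]
combined with the addition to $F$ of an element of $\ii\pi\epsilon\mathbb Z$ and of a real affine function that makes $\beta(\zeta_0)=0$. By a diagonal argument, limits of rescaled limit eikonals are limit eikonals.

\begin{lemma}
\label{lem:limit}
A limit eikonal lies in $W^{1,r}_{\mathrm{loc}}$ for all $r<\infty$. Almost everywhere it satisfies
\begin{equation}
|Y-a\mu|\le|\mu X-a|\quad\text{for all }|\mu|\le1,
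\label{eq:ineq}
\end{equation}
which is equivalent to the first relation in \eqref{eq:eikonal}.
\end{lemma}
\begin{proof}
Since $\delbar F_j$ is locally bounded, $F_j$ is bounded in $W^{1,r}_{\mathrm{loc}}$. The same is true of the functions $G_j$ formed with a constant $\lambda=\mu$, $0<|\mu|<1$. Put $X_j'=\del G_j+\ol\beta_j-a_j/\mu$ and $Y_j'=\delbar G_j+\beta_j-a_j\mu$. By \eqref{eq:G}, $|Y'_j|=|\mu X'_j|$, that is,
\[
(1-|\mu|^2)|X'_j|^2=|X_j'|^2-|Y_j'|^2.
\]
The left side is weakly lower semicontinuous. The right side is a Jacobian plus affine terms, so it is weakly continuous. This proves \eqref{eq:ineq}.

If $|X|>a$, the choice $\mu=a/X$ gives $Y=a^2/X$. If $|X|\le a$, then $|\mu|=1$ gives $|Y-w|^2\le|\ol X-w|^2$ for $|w|=a$. This inequality is affine in $w$, so it holds for $w=\ol X$, and $Y=\ol X$. The converse is a direct check.
\end{proof}

\subsection{Local accuracy of the WKB approximation}
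The next lemma says that a solution whose logarithm is roughly affine is a WKB solution. It is an improvement of flatness in the spirit of \cite{Savin}. Let $D_r=\{|\zeta|<r\}$.

\begin{lemma}
\label{lem:flat}
For each $\sigma\in(0,1)$ there are $\delta>0$, $\nu>1$ and $C$ with the following property. Let $\ell=\ell(0)+X_0\zeta+a_0^2\ol\zeta/X_0$, where $|X_0|=1$ and $0\le a_0\le\sigma$. Let $v=\ee^{F/\epsilon}$ solve \eqref{eq:Vekua} on $D_1$, and suppose that
\begin{equation}
\epsilon+\|F-\ell\|_{L^\infty}+\|a-a_0\|_{C^3}+\|\beta\|_{C^3}<\delta.
\label{eq:flat}
\end{equation}
\begin{itemize}
\item[(i)] There is a solution $\mathsf f$ of $XY=a^2$ on $D_{1/2}$ with $\|\mathsf f-\ell\|_{C^{3,1/2}}\le\frac14(1-\sigma)$ and $|F-\mathsf f|\le C\epsilon$.
\item[(ii)] Let $v'=v\ee^\gamma$ be another solution, with $|\im\gamma|\le\pi$. Form $V,V'$ using the function $\lambda=a/X$ of $\mathsf f$, and set $\tilde\gamma=\log(V'/V)$. Then on $D_{1/4}$,
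\[
\|\nabla\tilde\gamma\|_{L^{2\nu}}\le C,\qquad\|\tilde\gamma-\gamma\|_{L^\infty}+\|\delbar\tilde\gamma\|_{L^{2\nu}}\le C\|a\|_{C^1},\qquad\|\mathsf L\tilde\gamma\|_{W^{-1,\nu}}\le C\epsilon.
\]
\end{itemize}
\end{lemma}
\begin{proof}
The constants $C,M$ below depend only on $\sigma$, and $\frac12\le r\le1$. The operator $\delbar+(a_0/X_0)^2\del$ is the Cauchy-Riemann operator in suitable linear coordinates. On $D_r$ it has bounded right inverses $C^{2,1/2}\to C^{3,1/2}$ and $W^{-1,\nu}\to L^\nu$. So does the linearization $\mathsf L=\delbar+\lambda^2\del$ of $Y-a^2/X$ at any function close to $\ell$ in $C^{3,1/2}$. By contraction, such a function can be corrected to an exact solution of $XY=a^2$, with a correction of $C^{3,1/2}$ norm at most $C\|XY-a^2\|_{C^{2,1/2}}$.

Let $\mathsf f$ be an exact solution close to $\ell$ on $D_r$, and put $g=G-\mathsf f$. Then \eqref{eq:G} reads
\begin{equation}
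\delbar g=-E\cdot\ol{\lambda\del g+\epsilon\del\lambda}.
\label{eq:g}
\end{equation}
This is a uniformly elliptic Beltrami equation with a source of size $\epsilon$. The interior estimates for such equations \cite[Chapter 5]{AIM} give, for some $\nu>1$,
\begin{equation}
\begin{split}
\|\nabla g\|_{L^{2\nu}(D_{r-\rho})}&\le C\rho^{-M}(\|\im g\|_{L^\infty(D_r)}+\epsilon),\\
\|g\|_{L^\infty(D_{r-\rho})}&\le C\rho^{-M}(\|g\|_{L^1(D_r)}+\epsilon).
\end{split}
\label{eq:interior}
\end{equation}
Let $\mathsf T=X\delbar+\ol X\del$. From \eqref{eq:g} and its conjugate,
\[
\mathsf Lg+\epsilon\lambda\del\lambda=-E\left(\ol\lambda X^{-1}\mathsf T\ol g+\epsilon\ol{\del\lambda}\right).
\]
For $\mathsf u=\im\mathsf f$ we have $2\ii\del\mathsf u=(1-|\lambda|^2)X\neq0$. Hence $\mathsf T\ol g$ is a $C^2$ multiple of $\dd\mathsf u\wedge\dd\ol g$, and $1$ is a $C^2$ multiple of $\del\mathsf u$. Substituting
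\[
E\,\dd\mathsf u=\tfrac{\ii\epsilon}2\dd E-E\,\dd(\im g),\qquad\dd E\wedge\dd\ol g=\dd(E\,\dd\ol g),
\]
we obtain
\begin{equation}
\mathsf Lg+\epsilon\lambda\del\lambda=h_0+\operatorname{div}h_1,\qquad|h_0|+|h_1|\le C(\epsilon+|\nabla g|)^2.
\label{eq:homog}
\end{equation}

Suppose that $|F-\mathsf f|\le e$ on $D_r$, where $\epsilon\le e\le1$. By \eqref{eq:interior} and \eqref{eq:homog}, on $D_{r-\rho}$ we can write $g=g_0+g_1$ with $\mathsf Lg_0=0$ and $\|g_1\|_{L^\nu}\le C\rho^{-M}(e^2+\epsilon)$. Schauder estimates give $\|g_0\|_{C^{3,1/2}(D_{r-2\rho})}\le C\rho^{-M}e$. If this is small, then $\mathsf f+g_0$ solves the eikonal equation up to an error $C\rho^{-M}e^2$, and we correct it to an exact solution $\mathsf f'$. Then $\|F-\mathsf f'\|_{L^\nu}\le C\rho^{-M}(e^2+\epsilon)$. Applying \eqref{eq:interior} with $\mathsf f'$ in place of $\mathsf f$, we find on $D_{r-3\rho}$ that
\begin{equation}
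|F-\mathsf f'|\le C\rho^{-M}(e^2+\epsilon),\qquad\|\mathsf f'-\mathsf f\|_{C^{3,1/2}}\le C\rho^{-M}e.
\label{eq:Newton}
\end{equation}

Start from a correction of $\ell$, with $e_0=C\delta$, and iterate with $\rho_j=2^{-j}/100$. As long as $e_j^2\ge\epsilon$ we may take $e_{j+1}=C2^{Mj}e_j^2$, so $e_j\le(C\delta)^{2^j}$. Once $e_j^2<\epsilon$, apply \eqref{eq:Newton} one last time with $e=\sqrt\epsilon$ and $\rho=1/100$. The total change in $C^{3,1/2}$ is at most $C\sqrt\delta$, so every step is legitimate when $\delta$ is small. This proves (i).

In (ii), both $g$ and the corresponding function $g'$ solve \eqref{eq:g} and have imaginary parts of size $\epsilon$. By \eqref{eq:interior} their gradients are $O(\epsilon)$ in $L^{2\nu}$. Since $\tilde\gamma=(g'-g)/\epsilon=\gamma+O(|\lambda|)$, the claims follow by subtraction in \eqref{eq:g} and \eqref{eq:homog}.
\end{proof}

For a limit eikonal $f=\lim\epsilon_j\log v_j$, let $\mathcal A$ be the open set of points near which $f$ is smooth and $|X|>a$. We record two consequences.
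\begin{itemize}
\item[(F1)] If a rescaling of $f$ satisfies \eqref{eq:flat} with $\epsilon=0$, then it obeys the $C^{3,1/2}$ bound in (i). By elliptic regularity the corresponding disk $D_{1/2}$ lies in $\mathcal A$.
\item[(F2)] Let $v_j'$ be solutions with $v_j'/v_j$ locally bounded on an open subset of $\mathcal A$, and let $\lambda=a/X$ belong to $f$. Then the functions $(v'_j-\ol{\lambda v'_j})/(v_j-\ol{\lambda v_j})$ are precompact for locally uniform convergence, and their limits are holomorphic.
\end{itemize}
For (F2), note that \eqref{eq:flat} holds after rescaling near each point of $\mathcal A$, and that the functions $\mathsf f$ converge to $f$ in $C^3$. Then apply (ii) to $v_j+cv_j'$ with $c>0$ small.

\section{The Eikonal Problem}
\label{sec:eikonal}
\subsection{Existence, uniqueness and regularity}
Write $f=\phi+\ii u$. Since $\mathsf b=\ol\beta\,\dd\zeta+\beta\,\dd\ol\zeta$, we have
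\begin{equation}
\dd u=\im\bigl((X-\ol Y)\dd\zeta\bigr),\qquad\vartheta:=\dd\phi+\mathsf b=\re\bigl((X+\ol Y)\dd\zeta\bigr).
\label{eq:real}
\end{equation}

\begin{lemma}
\label{lem:boundary}
A limit eikonal is locally Lipschitz, $|X|\le a$ almost everywhere outside $\mathcal A$, and $|\lambda|\to1$ at $\del\mathcal A$. Hence $u\in C^1$ and $\mathcal A=\{\nabla u\ne0\}$.
\end{lemma}
\begin{proof}
Since $\delbar f$ is locally bounded, $\del f$ is locally in BMO. Let $X_r$ be its mean over the disk of radius $r$ about a given point. On that disk, $f$ is within $Cr$ of a holomorphic affine function with slope $X_r$, and $|X_r-X_{r/2}|\le C$. If $|X_r|$ exceeds a large constant, (F1) with $a_0=0$ gives $|\del f|\le2|X_r|$ at the center. Using the first dyadic radius at which this happens, if there is one, we obtain a local bound on $\del f$. Next, (F1) shows that every point of differentiability with $|X|>a$ and $XY=a^2$ lies in $\mathcal A$.

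Suppose that $\zeta_j\in\mathcal A$ tends to $\zeta_0\notin\mathcal A$ with $|\lambda(\zeta_j)|\le\sigma<1$. Let $\ell_j$ be the first-order Taylor polynomial of $f$ at $\zeta_j$, and put
\[
e_j(r)=r^{-1}\sup_{|\zeta-\zeta_j|\le r}|f-\ell_j|.
\]
Choose $\delta_1>0$ so that (F1) applies when $r$ is small and $e_j(r)\le\delta_1$. For each small $r$ we have $e_j(r)>\delta_1$ for large $j$, because $\zeta_0\notin\mathcal A$. Since $e_j(0+)=0$, there are $r_j\to0$ with $e_j(r_j)=\delta_1$. Blowing up at these scales gives a Lipschitz limit eikonal $f_\infty$ on $\C$, with $a$ constant and $\beta=0$. By (F1) it is smooth near $0$, with $|X(0)|>a$, and it is not affine.

For $|\xi|>a$ put $h_\xi=f_\infty-\xi\zeta-a^2\ol\zeta/\xi$. By \eqref{eq:ineq}, $h_\xi$ is quasiregular. It is nonconstant and grows at most linearly, so it is a polynomial composed with a quasiconformal homeomorphism of $\C$. Therefore $\min_{|\zeta|=r}|h_\xi|$ and $\max_{|\zeta|\le r}|h_\xi|$ are comparable for large $r$. Both are at least $cr$: otherwise (F1) would give $|\nabla^2f_\infty|\le C/r$ on $D_{r/2}$ for a sequence $r\to\infty$. It follows that the degree of $h_\xi$ is locally constant in $\xi$. It equals one for large $\xi$, so every $h_\xi$ is a homeomorphism.

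For $\xi=X(0)$, however, $h_\xi$ has a critical point at $0$, and near $0$ it solves a Beltrami equation with smooth coefficient. A homeomorphic solution of such an equation has no critical point. This contradiction proves that $|\lambda|\to1$. The last statement follows from \eqref{eq:real}.
\end{proof}

Let $\epsilon\to0$ and $\Phi_\epsilon\to\Phi$. By \eqref{eq:similarity} and Lemma~\ref{lem:limit}, the functions $F_1$ are precompact, and their limits are limit eikonals solving \eqref{eq:eikonal}.

Any two solutions of \eqref{eq:eikonal} satisfy $\|X_1-X_2\|_{L^2}=\|Y_1-Y_2\|_{L^2}$, because the Beurling transform is unitary. Pointwise, $|Y_1-Y_2|\le|X_1-X_2|$. By \eqref{eq:ineq} this improves by the factor $a/|X_1|$ where $|X_1|>a$. So $X_1=X_2$ almost everywhere on the set where either has modulus greater than $a$. This proves the uniqueness of $u$, and of $f$ on $\Omega$.

On the unit disk about a distant point $\zeta_0$, \eqref{eq:similarity} shows that $F_c/|\Phi'(\zeta_0)|$ satisfies \eqref{eq:flat} with $a_0=0$. Hence $\Omega$ contains the exterior of a disk, and $\lambda$ decays rapidly. The principal solution of the Beltrami equation, with coefficient cut off to a neighborhood of infinity, is a holomorphic coordinate $\zeta+O(|\zeta|^{-1})$ there. It has a complete asymptotic expansion in powers of $\zeta^{-1}$. Thus $\Omega\cup\{\infty\}$ is a Riemann surface.

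Finally, compactness, uniqueness and (F1) show that the set $\{(\zeta,\Phi):\zeta\in\Omega(\Phi)\}$ is open for $\Phi$ of fixed degree, and that $f$ and $\lambda$ are continuous on it.

\subsection{Rays}
By (H1), the relation $XY=a^2$ defines a complex hypersurface in the complexified phase space. It has coordinates $(\zeta,\tilde\zeta,\lambda)$, where $\tilde\zeta$ is near $\ol\zeta$, $X=a/\lambda$ and $Y=a\lambda$. Its characteristic vector field moves $(\zeta,\tilde\zeta)$ with velocity $(Y,X)$. The real points are those with $\tilde\zeta=\ol\zeta$ and $|\lambda|=1$. The real orbits are the rays, and $\lambda$ is their unit tangent.

Let $\hat\Omega=\{(\zeta,\ol\zeta,\lambda(\zeta)):\zeta\in\Omega\}$. If $I$ is a local holomorphic first integral, then $X\mathsf LI=(X\delbar+Y\del)I=0$ on $\hat\Omega$ by the chain rule. So \emph{first integrals are holomorphic functions on $\Omega$}. This is the twistor description of geodesic flows used in \cite{LM,BP}. By Lemma~\ref{lem:boundary}, the closure of $\hat\Omega$ is $\hat\Omega\cup Z$, where $Z$ is a compact set of real points.

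Near each real point, the method of characteristics provides a \emph{chart}. This is a real-analytic family $f^\kappa(\zeta)$ of solutions of $XY=a^2$, where $\zeta$ lies in a disk $O$ and $\kappa$ lies in a disk centered on $\R$. It is holomorphic in $\kappa$ and real for real $\kappa$. The pair $(\zeta,\kappa)$ can replace $(\zeta,\lambda)$ as coordinates, and $|\lambda|<1$ exactly when $\im\kappa>0$. By Jacobi's theorem, $\kappa$ and $\del_\kappa f^\kappa$ are independent first integrals. If the disks are small, then for each $\kappa$
\begin{equation}
\zeta\mapsto\left(\re\del_\kappa f^\kappa,\ \frac{\im\del_\kappa f^\kappa}{\im\kappa}\right)\quad\text{is an embedding of $O$.}
\label{eq:embed}
\end{equation}
Indeed, for real $\kappa$ this map is $(\del_\kappa f^\kappa,\del^2_\kappa f^\kappa)$, and its differential is invertible because $\kappa\mapsto\dd f^\kappa(\zeta)$ traces a circle. We fix countably many charts covering the real points.

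\begin{lemma}
\label{lem:orbit}
The set $Z$ contains no half-orbit.
\end{lemma}
\begin{proof}
Otherwise $Z$ contains a minimal invariant set, and hence a recurrent orbit. Let $\gamma(s)$ be the corresponding ray. It lies in $\del\Omega$, so $u$ is constant on it.

We use the following fact \cite[Theorem 2.5]{ABC}. For a compactly supported Lipschitz function on the plane and almost every level, each nontrivial component of the level set is a rectifiable simple closed curve. Almost everywhere on this curve the gradient is nonzero, and the unit tangent is the normalized gradient rotated by a right angle. We apply this to $u$, cut off far away. By \eqref{eq:real}, on $\mathcal A$ the form $\vartheta$ is directed along the level curves and $|\vartheta|=a(|\lambda|+|\lambda|^{-1})\ge A$. So $\vartheta\ge A\,\dd s$ along almost every level curve, suitably oriented.

Fix $\zeta_0$ on $\gamma$ and put $A_0=A(\zeta_0)$. We argue as in \cite{CE}. By Lemma~\ref{lem:boundary}, $|\vartheta|\le A_0+o(1)$ near $\zeta_0$. Hence any blow-up limit $\phi_\infty$ of $\phi+2\re(\ol{\beta(\zeta_0)}\zeta)$ at $\zeta_0$, along scales $r_j\to0$, is $A_0$-Lipschitz. Choose level curves as above that pass within $o(r_j)$ of $\zeta_0$, with levels different from $u(\zeta_0)$, and parametrize them periodically by arclength. A subsequence of their blow-ups converges to a $1$-Lipschitz map $\R\to\C$ along which $\phi_\infty$ grows at rate at least $A_0$. This forces the limit to be a straight line, with some direction $\mathbf e$, and $\phi_\infty$ to be linear with gradient $A_0\mathbf e$. The level curves do not meet $\gamma$, so $\mathbf e=\pm\gamma'$. The set of blow-up limits is connected. Thus $\phi$ is differentiable at $\zeta_0$, with $\vartheta=\pm A\gamma'$.

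By the intermediate value property of derivatives, the sign is constant along $\gamma$. So the tangent of $\gamma$ is determined by its position, and $\gamma$ is injective or simple closed. The identity $\int\vartheta=\pm\int A\,\dd s$ passes to limits of arcs of $\gamma$. By differentiability at $\gamma(0)$, it follows that $\gamma(s_j)\to\gamma(0)$ implies $\gamma'(s_j)\to\gamma'(0)$. Therefore $\gamma$ crosses a short transversal at $\gamma(0)$ always in the same direction. As in the Poincar\'e-Bendixson theorem, successive crossings are monotone, so recurrence forces $\gamma$ to be closed. Then $\oint\mathsf b=\oint\vartheta=\pm\oint A\,\dd s$, contrary to (H2).
\end{proof}

\subsection{Finiteness of the genus}
We use Alexander's reflection principle \cite{Alexander}, \cite[\S20]{Chirka}. \emph{Let $\mathbb B\subset\C^2$ be a ball centered at $0$, let $\mathcal V$ be a closed analytic subset of $\mathbb B\setminus\R^2$ of pure dimension one, and let $\mathcal V^*$ be its complex conjugate. Then the closure of $\mathcal V\cup\mathcal V^*$ in $\mathbb B$ is analytic of pure dimension one.} No boundary regularity is assumed in this theorem.

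\begin{proof}[End of the proof of Theorem~\ref{thm:curve}]
Take a point of $Z$. By Lemma~\ref{lem:orbit} it lies on an embedded compact orbit arc whose endpoints are not in $Z$. Near this arc choose holomorphic flow-box coordinates $(s,I)\in\C\times\C^2$ that are real exactly at the real points, and in which the arc is $[s_-,s_+]\times\{0\}$. Let $\mathbf x(s,I)\in\C^2$ be the Cartesian position. Since $\del_s\mathbf x\ne0$, at points with real position we have
\begin{equation}
|\im s|\le C|\im I|.
\label{eq:Ims}
\end{equation}
In particular $I\notin\R^2$ on $\hat\Omega$.

Let $N$ be a thin closed box around the arc, with $s_-\le\re s\le s_+$. On the compact set $(\hat\Omega\cup Z)\cap\del N$ we have $I\neq0$. Hence, for a small ball $\mathbb B$, the holomorphic map
\[
I:\hat\Omega\cap N\cap I^{-1}(\mathbb B)\to\mathbb B\setminus\R^2
\]
is proper. It is an immersion by \eqref{eq:embed}. Its image $\mathcal V$ is therefore analytic, and Alexander's theorem applies.

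After shrinking $\mathbb B$, the closure of $\mathcal V\cup\mathcal V^*$ is a finite union of branches meeting only at $0$. Each is parametrized by a disk, and is embedded away from the center. A branch that is not invariant under conjugation meets $\R^2$ only at $0$. An invariant branch meets $\R^2$ along a diameter of a suitable parameter disk. Thus $\mathcal V$ is a finite union of punctured disks and half-disks. The map $I$ is a finite unbranched covering of $\mathcal V$, so the same is true of its domain. We call these components \emph{pieces}.

Finitely many of the sets $\operatorname{int}N\cap I^{-1}(\frac12\mathbb B)$ cover $Z$. So every divergent sequence in $\Omega\cup\{\infty\}$ has a subsequence that approaches the center or the diameter of one of finitely many pieces. All such sequences in a given piece define the same end. Hence $\Omega$ is finitely connected, and Koebe's uniformization theorem gives $\Sigma$ and $\eta$.
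\end{proof}

We will use the classical solvability of the modified Dirichlet problem. Given a real-analytic real function on $\del\Sigma$, there is a unique function, holomorphic on $\ol\Sigma$ and zero at infinity, whose imaginary part differs from the given function by a constant on each $C_j$. In particular $\mathcal U_p$ exists and is unique.

\begin{lemma}
\label{lem:germ}
At all but finitely many points of $\del\Sigma$, the pair $(\zeta,\lambda)$ extends continuously. In a chart around such a boundary value, $\kappa$ is a conformal boundary coordinate on $\Sigma$. Moreover, there is a function $G(\kappa)$, holomorphic across $\R$ and with $G'$ real on $\R$, such that for $\im\kappa>0$ the point $\zeta=\zeta(\kappa)\in O\cap\Omega$ satisfies
\begin{equation}
G'(\kappa)+\del_\kappa f^\kappa(\zeta)=0,\qquad f(\zeta)=G(\kappa)+f^\kappa(\zeta).
\label{eq:germ}
\end{equation}
\end{lemma}
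\begin{proof}
By Schwarz reflection, the diameters of the half-disk pieces are mapped analytically onto arcs of $\del\Sigma$, and these arcs cover $\del\Sigma$. Let $\tau$ be the parameter of such a piece, and let $\tau\to\tau_0\in\R\setminus\{0\}$. Divide the equation $\im\mathbf x(s,I(\tau))=0$ by $\im\tau$ and use \eqref{eq:Ims}. At any cluster value of $s$ we find that $\del_I\mathbf x\cdot I'(\tau_0)$ is parallel to $\del_s\mathbf x$. So the cluster values are zeros of the normal component of a Jacobi field. This component is nontrivial because $I'(\tau_0)\neq0$, and so its zeros are isolated. The cluster set is connected, hence a point. This proves continuity.

The holomorphic functions $\kappa$ and $\del_\kappa f^\kappa$ now have real boundary values, so they extend by reflection. The derivative of $\kappa$ is nonzero on the boundary because $\im\kappa>0$ inside. Finally, $G:=f-f^\kappa$ satisfies $\dd G=-\del_\kappa f^\kappa\,\dd\kappa$.
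\end{proof}

\section{The Whitham Equations}
\label{sec:Whitham}
\subsection{Uniform estimates}
A dot will denote the derivative at $s=0$ along $\Phi+s\epsilon p$.

\begin{lemma}
\label{lem:uniform}
The following hold uniformly for small $\epsilon$, for $\Phi$ in a compact set of polynomials of degree $d$, and for bounded $p$ of degree at most $d$.
\begin{itemize}
\item[(a)] $|R^\epsilon[\Phi]|\le C$, and $\varphi_2/\varphi_1=\frac12R^\epsilon[\Phi]\zeta^{-1}+O(|\zeta|^{-2})$ as $\zeta\to\infty$.
\item[(b)] $\dot v_c=h\varphi_1+\ol h\varphi_2$ with $|h|\le C|c|(1+|\zeta|)^d$ on $\C$, and $\dot v_c/v_c=p+O(|\zeta|^{-1})$ as $\zeta\to\infty$.
\item[(c)] On each compact subset of $\{(\zeta,\Phi):\zeta\in\Omega(\Phi)\}$ we have $|\varphi_2/\varphi_1|\le1-1/C$ for small $\epsilon$, and $\epsilon\log\varphi_1\to f$.
\end{itemize}
\end{lemma}
\begin{proof}
We use an elementary principle. Let $y$ be continuous for $|\zeta|\ge\rho_0$, tend to zero at infinity, and satisfy $|y|\le M$ for $\rho_0\le|\zeta|\le\rho_0+1$. Suppose that on each disk of radius $\frac18$ it is within $M|\zeta|^{-10}$ of an analytic function of $\zeta$. Then $y=y_1\zeta^{-1}+O(M|\zeta|^{-2})$ with $|y_1|\le CM$. To see this, glue the analytic functions by a partition of unity, cut off near $|\zeta|=\rho_0$, and write the result as the Cauchy transform of its $\delbar$-derivative.

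(a) The function $\gamma=\log(v_\ii/v_1)$ has $0<\im\gamma<\pi$, and $\varphi_2/\varphi_1=(\ii-\ee^\gamma)/(\ii+\ee^\gamma)$. This expression is analytic and Lipschitz in $\gamma$ on a slightly wider strip. By Lemma~\ref{lem:flat}(ii), on distant disks $\gamma$ differs from an analytic function by a rapidly decaying amount. So the principle applies to $\varphi_2/\varphi_1$.

(b) Let $|c|=1$. For fixed $\epsilon$, \eqref{eq:similarity} shows that $y=\dot v_c/v_c-p$ tends to zero. Hence $M:=1+\sup(1+|\zeta|)^{-d}|h|$ is finite. By (a), $|h|$ and $|\dot v_c/v_c|$ are comparable for large $\zeta$. On a distant unit disk, apply Lemma~\ref{lem:flat}(ii) to the solution $v_c+\dot v_c/(2\sup|\dot v_c/v_c|)$. The principle then gives $|y|\le CM/|\zeta|$.

Since $\dot v_c$ solves \eqref{eq:Vekua}, we have $\varphi_1\delbar h+\varphi_2\ol{\del h}=0$. So $h$ is locally quasiregular and $|h|$ obeys the maximum principle. Applying it in a large disk $D_\rho$ gives $M\le C\rho^d+CM/\rho$. Hence $M\le C$.

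(c) Take any sequence $\epsilon\to0$, $\Phi_\epsilon\to\Phi$. By Lemma~\ref{lem:flat}(ii), the oscillation of $\gamma$ is locally bounded in $\Omega$. By (a), so is $\gamma$ itself. By (F2), the limits of $\tilde\gamma$ are holomorphic. They have $0\le\im\tilde\gamma\le\pi$ and equal $\ii\pi/2$ at infinity, so both inequalities are strict. This is the first claim. The second follows because $F_1-\epsilon\log\varphi_1=O(\epsilon)$.
\end{proof}

By (b), $\dot\varphi_1/\varphi_1-p=O((1+|\zeta|)^{-1})$ on all of $\C$. Integrating in $\Phi$ and using (c), we get for $\tilde\Phi$ near $\Phi$
\begin{equation}
|\tilde f-f-(\tilde\Phi-\Phi)|\le\frac{C\|\tilde\Phi-\Phi\|}{1+|\zeta|}\quad\text{on }\Omega(\Phi)\cap\Omega(\tilde\Phi).
\label{eq:Lip}
\end{equation}

\subsection{Variation of the eikonal}
\begin{proof}[Proof of Theorem~\ref{thm:Whitham}]
We have $(\delbar+\lambda\tilde\lambda\del)(\tilde f-f)=0$. Together with \eqref{eq:Lip}, this shows that the difference quotients of $f$ in $\bs$ form a normal family. Apply Rademacher's theorem at a countable dense set of $\zeta$. It follows that for almost every $\bs$, $f$ is differentiable in $\bs$ at every $\zeta\in\Omega$. The derivative $\del_{s_i}f$ is holomorphic, is bounded on bounded sets, and equals $\del_{s_i}\Phi+O(|\zeta|^{-1})$. We must show that its imaginary part is constant on each $C_j$.

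Fix a chart and a $\kappa$-disk $U$ in it, with rational real center and rational radius. Call an element $G$ of the disk algebra of $U$ \emph{admissible at $\bs$} if $G'$ is real on $\R$ and, for each $\kappa\in U$ with $\im\kappa>0$, some $\zeta\in O\cap\Omega(\Phi(\bs))$ satisfies \eqref{eq:germ}. For each member of a countable base of the disk algebra, consider the set of $\bs$ at which it contains an admissible function. Discard the points of this set at which its outer density is not one. Doing so for all charts and disks, we discard a null set. At any remaining $\bs$, every admissible $G$ is a limit of functions $G_l$ admissible at points $\bs_l\to\bs$, where $\delta_l:=|\bs_l-\bs|>0$ and $(\bs_l-\bs)/\delta_l$ tends to the $i$th coordinate vector.

Take $G$ from Lemma~\ref{lem:germ}. By \eqref{eq:embed}, $\zeta(\kappa)$ is real-analytic across $\R$, and so is
\[
\mathcal D(\kappa):=G''(\kappa)+(\del_\kappa^2f^\kappa)(\zeta(\kappa)).
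\]
Differentiating \eqref{eq:germ} shows that $\mathcal D\neq0$ for $\im\kappa>0$. So near all but isolated points of $\R$ we have $|\mathcal D|\ge c(\im\kappa)^K$ for some $K\ge1$. Choose $U$ inside such a neighborhood. Let $M(r)$ be the maximum of $|G_l-G|$ on the concentric disk of radius $r$. Fix radii $r_1<r_2<r_3$ smaller than that of $U$, and put $M=M(r_3)$ and $\alpha=1/(2K+2)$.

Let $\kappa$ lie in the closed disk of radius $r_2$, with $\im\kappa\ge M^\alpha$, and let $\zeta=\zeta(\kappa)$. For large $l$, Rouch\'e's theorem shows that $\kappa'\mapsto G_l(\kappa')+f^{\kappa'}(\zeta)$ has a critical point within $CM(\im\kappa)^{-K}<\frac12\im\kappa$ of $\kappa$. By \eqref{eq:embed} and the admissibility of $G_l$, the point $\zeta$ lies in $\Omega(\Phi(\bs_l))$, and the critical value is $f(\zeta;\bs_l)$. Therefore
\begin{equation}
f(\zeta;\bs_l)-f(\zeta;\bs)=(G_l-G)(\kappa)+O\bigl(M^2(\im\kappa)^{-2K}\bigr).
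\label{eq:critical}
\end{equation}
By \eqref{eq:Lip}, $G_l-G=O(\delta_l+M^{1+\alpha})$ at these points. Let $c_l$ be the constant value of $\im(G_l-G)$ on $\R$. By reflection, $G_l-G-2\ii c_l$ obeys the same bound at the conjugate points. The rest of the circle of radius $r_2$ has length $O(M^\alpha)$. Cauchy's theorem on this circle gives $c_l=O(\delta_l+M^{1+\alpha})$, and Cauchy's formula then gives
\[
M(r_1)\le C\left(\delta_l+M(r_3)^{1+\alpha}\right).
\]
By the three-circles theorem, $M(r_3)\le M(r_1)^\theta$ for large $l$, and $\theta(1+\alpha)>1$ if $r_3$ is close to $r_1$. Hence $M(r_1)\le C\delta_l$. By \eqref{eq:critical}, any limit of $(G_l-G)/\delta_l$ is a holomorphic continuation of $\del_{s_i}f$ across $\R$, and its imaginary part is constant on $\R$.

The points of $C_j$ at which there is no such continuation therefore form a closed countable set. This set has no isolated point. Indeed, a jump of the imaginary part would produce a logarithmic singularity of the bounded function $\del_{s_i}f$, and without a jump the singularity is removable. So the set is empty, and $\del_{s_i}f=\mathcal U_i$. The last assertion follows because $f$ is locally Lipschitz in $\bs$.
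\end{proof}

\section{Asymptotics of the Reflection Coefficient}
\label{sec:R}
\subsection{The model problem}
\begin{lemma}
\label{lem:model}
The problem \eqref{eq:model} has a unique solution. It is continuous in $\chi$, and $m_\chi:=w_2/w_1$ satisfies $|m_\chi|<1$ in $\Sigma$. If $m$ is holomorphic on $\ol\Sigma$, vanishes at infinity, and maps each $C_j$ bijectively onto the unit circle, then $m=m_\chi$ for some $\chi$.
\end{lemma}
\begin{proof}
Let $n\ge1$. The boundary condition says that $(w_1,\ol w_2)$ is a section of a line bundle of degree $n$ on the double of $\Sigma$, which has genus $n-1$. By the Riemann-Roch theorem, the space of sections has dimension at least two.

For any section and any $c$, the function $h=cw_1+\ol cw_2$ satisfies $h=\ee^{\ii\chi_j}\ol{\mathsf nh}$ on $C_j$, so $(h,\ol h)$ is also a section. The function $h\,\mathsf n^{1/2}\ee^{-\ii\chi_j/2}$ is real on $C_j$ and changes sign after one turn, so it has a zero. This accounts for all $n$ zeros. Hence $h\equiv0$, or $h$ has no zeros in $\Sigma$. It follows that evaluation at infinity is injective on sections, and thus bijective onto $\C^2$. It also follows that $|w_2|<|w_1|$ for the solution of \eqref{eq:model}. Continuity follows from uniqueness and normal families, since the boundary condition continues solutions across $\del\Sigma$.

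Given $m$, the function $m\mathsf n$ has winding number zero on each $C_j$, so $m\mathsf n=\ee^{2\ii\varsigma}$ with $\varsigma$ real. Solve the modified Dirichlet problem $\im\log w_1=\frac12\chi_j-\varsigma$, and put $w_2=mw_1$.
\end{proof}

\subsection{Limits of the scattering solution}
Let $\Phi=\Phi_0+k\zeta$. On $\Omega$ define
\[
B_1:=\varphi_1-\ol{\lambda\varphi_2},\qquad B_2:=\varphi_2-\ol{\lambda\varphi_1},\qquad m^\epsilon:=B_2/B_1,
\]
so that $v_c-\ol{\lambda v_c}=cB_1+\ol cB_2$. Define $P_1^\epsilon,P_2^\epsilon$ by
\begin{equation}
\epsilon\del_k(\varphi_1,\ol\varphi_2)=P_1^\epsilon(\varphi_1,\ol\varphi_2)+P_2^\epsilon(\varphi_2,\ol\varphi_1).
\label{eq:P}
\end{equation}
By \eqref{eq:dbar-k}, for $p=K\zeta$ the function $h$ of Lemma~\ref{lem:uniform}(b) is $cKP_1^\epsilon+\ol{cKP_2^\epsilon}+\frac12\ol cKR^\epsilon$. We apply (F2) to $v_\ii$ and to $\dot v_c$, and use Lemma~\ref{lem:uniform}. For fixed $k$, the triples $(m^\epsilon,P_1^\epsilon,P_2^\epsilon)$ are then precompact on $\Omega$ as $\epsilon\to0$. Every \emph{limit triple} $(m,P_1,P_2)$ has these properties:
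\begin{itemize}
\item $m$, $\mathcal P:=P_1+P_2m$ and $\mathcal N:=\ol P_2+\ol P_1m$ are holomorphic;
\item $|m|<1$, $m(\infty)=0$, and $\mathcal P=\zeta+O(1)$ at infinity;
\item $P_1$ and $P_2$ are bounded on bounded subsets of $\Omega$.
\end{itemize}
The three holomorphic functions extend to the finitely many finite points removed from $\Sigma$. The function $m$ plays the role of a Weyl function.

\begin{lemma}
\label{lem:flow}
Fix $k$, and suppose that $m^\epsilon\to m_\chi$ along a sequence. If $p_\epsilon\to p$ among polynomials of degree at most $d$, then $R^\epsilon[\Phi+\epsilon p_\epsilon]\to\mathcal R_\Sigma(\chi-2\varpi(p))$ along that sequence.
\end{lemma}
\begin{proof}
Form $B_1',B_2'$ from the solution for $\Phi+\epsilon p_\epsilon$, using the same $\lambda$. By Lemma~\ref{lem:uniform}(b) and Gronwall's inequality,
\[
B_1'=t_1B_1+t_2B_2,\qquad B_2'=\ol t_2B_1+\ol t_1B_2,
\]
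where $t_1,t_2$ are uniformly bounded on bounded sets. Pass to a subsequence along which $R^\epsilon[\Phi+\epsilon p_\epsilon]\to R'$ and, by (F2), $B_i'/B_1$ tends to a holomorphic function $b_i$. By Lemma~\ref{lem:uniform}(a),(b),
\[
b_1=\ee^{p}(1+O(|\zeta|^{-1})),\qquad b_2/b_1=\tfrac12R'\zeta^{-1}+O(|\zeta|^{-2}).
\]
Let $(w_1,w_2)$ solve \eqref{eq:model}. Then $w_1b_1=t_1w_1+t_2w_2$ and $w_1b_2=\ol t_2w_1+\ol t_1w_2$, where $t_1,t_2$ now denote the limits. Consequently
\[
w_1b_2-\ee^{\ii\chi_j}\ol{\mathsf nw_1b_1}=\ol t_1\bigl(w_2-\ee^{\ii\chi_j}\ol{\mathsf nw_1}\bigr)+\ol t_2\bigl(w_1-\ee^{\ii\chi_j}\ol{\mathsf nw_2}\bigr)\to0\quad\text{at }C_j.
\]
Schwarz reflection, applied to $w_1(\ee^{-\ii\chi_j}\mathsf nb_2\pm b_1)$, continues $w_1b_1$ and $w_1b_2$ across $C_j$. The pair $\ee^{-\mathcal U_p}w_1(b_1,b_2)$ thus solves \eqref{eq:model} with phases $\chi-2\varpi(p)$. This identifies $R'$.
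\end{proof}

\subsection{The boundary condition}
It remains to show that typical limit triples have $m=m_\chi$. In one dimension, the Weyl function is real wherever the rotation number is constant, and this can be seen from averaged identities \cite{JM,Kotani}. We prove an analogue. For $\zeta,\zeta'\in\Omega$, let primes denote values at $\zeta'$, and put
\[
\mathcal J(\zeta,\zeta'):=\int_{|\omega|=1}\bigl|(P_1+\omega P_2)-(P_1'+\omega P_2')\bigr|^2\,\frac{1-|m|^2}{|\omega-m|^2}\,\frac{1-|m'|^2}{|\omega-m'|^2}\,\frac{|\dd\omega|}{2\pi}.
\]
Define $\mathcal J^\epsilon$ in the same way from $(m^\epsilon,P_1^\epsilon,P_2^\epsilon)$. Let $\operatorname{Jac}\Gamma=|\del_k\Gamma|^2-|\delbar_k\Gamma|^2$.

\begin{lemma}
\label{lem:crossing}
Fix $\zeta,\zeta'$. On the open set of $k$ for which both lie in $\Omega$, the functions $\mathcal J^\epsilon(\zeta,\zeta')$ converge weakly to $\operatorname{Jac}(f(\zeta)-f(\zeta'))$.
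\end{lemma}
\begin{proof}
First replace $\lambda(\zeta)$ and $\lambda(\zeta')$, in the definition of $B_1,B_2$, by constants in the unit disk. For $|c|=1$ put $b=cB_1+\ol{cB_2}$. By \eqref{eq:P} and \eqref{eq:dbar-k},
\[
\epsilon\del_kb=P_1^\epsilon b+P_2^\epsilon\ol b,\qquad\epsilon\delbar_kb=\tfrac12\ol{R^\epsilon}\,\ol b.
\]
Define $b'$ likewise at $\zeta'$, with a constant $c'$. Let $\omega=\ol b/b$, $\omega'=\ol{b'}/b'$ and $\Gamma=\epsilon\log(b/b')$. Then
\[
\operatorname{Jac}\Gamma=|P_1^\epsilon+\omega P_2^\epsilon-P_1^{\epsilon\prime}-\omega'P_2^{\epsilon\prime}|^2-\tfrac14|R^\epsilon|^2|\omega-\omega'|^2.
\]
By Lemma~\ref{lem:uniform}, $\Gamma$ is uniformly Lipschitz in $k$ and tends locally uniformly to $f(\zeta)-f(\zeta')$.

Let $\varrho\ge0$ be a smooth function with mean one on the unit circle. Since $\omega/\omega'=\ee^{-2\ii\im\Gamma/\epsilon}$, the form $(\varrho(\omega/\omega')-1)\,\dd(\im\Gamma)$ is the differential of a function bounded by $2\pi\epsilon$. Integration by parts and the weak continuity of Jacobians give
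\[
\varrho(\omega/\omega')\operatorname{Jac}\Gamma\rightharpoonup\operatorname{Jac}(f(\zeta)-f(\zeta')),
\]
uniformly in $\varrho,c,c'$. If $c$ is uniformly distributed, then so is $z=\ol{cB_1}/(cB_1)$, and $\omega=(z+m^\epsilon)/(1+z\ol{m^\epsilon})$ has density $(1-|m^\epsilon|^2)/|\omega-m^\epsilon|^2$. Average over $c,c'$ and let $\varrho$ concentrate at $1$. The left side becomes $\mathcal J^\epsilon$.

This proves the lemma for constant values of $\lambda$. The general case follows by localization, because $\lambda$ is continuous in $k$ and $\mathcal J^\epsilon$ is equicontinuous in the two constants by Lemma~\ref{lem:uniform}(c).
\end{proof}

Let $C_j^\delta$ be the circle $|\eta-\eta_j|=r_j+\delta$.

\begin{lemma}
\label{lem:rigid}
Suppose that a limit triple satisfies
\begin{equation}
\sum_j\iint_{C_j^\delta\times C_j^\delta}\mathcal J\,|\dd\eta|\,|\dd\eta'|\to0
\label{eq:vanish}
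\end{equation}
along a sequence $\delta\downarrow0$. Then $m=m_\chi$ for some $\chi$.
\end{lemma}
\begin{proof}
Fix $j$, and put $H=(\omega+m)/(\omega-m)$. The positive measures $\re H\,|\dd\eta|$ on $C_j^\delta$ have bounded mass. Pass to a subsequence along which \eqref{eq:vanish} holds without the integration in $\omega$, for almost every $\omega$. By the Cauchy-Schwarz inequality, for each such $\omega$ there is a constant $\Lambda(\omega)$ with
\begin{equation}
\liminf_{\delta\downarrow0}\int_{C_j^\delta}|P_1+\omega P_2-\Lambda(\omega)|\re H\,|\dd\eta|=0.
\label{eq:Clark}
\end{equation}
For $c\in\C$ and $h=cP_1+\ol{c\omega P_2}$ we have
\[
\frac{c\omega\mathcal P+\ol c\mathcal N}{\omega-m}=H\re h+\ii\im h,\qquad\re h=\re\bigl(c(P_1+\omega P_2)\bigr).
\]
Subtract $H\re(c\Lambda)$. We obtain a holomorphic function whose real part tends to zero in $L^1$ on a sequence of circles $C_j^\delta$. By reflection, this function continues across $C_j$. Combining $c=1$ and $c=\ii$, we see that
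\[
Q_\omega:=\frac{\mathcal P-\Lambda(\omega)}{m-\omega}\qquad\text{and}\qquad\frac{\mathcal N}{\omega-m}-\frac12\ol{\Lambda(\omega)}H
\]
continue holomorphically across $C_j$.

Take two such values $\omega_1\neq\omega_2$. The functions $Q_{\omega_1}$ and $Q_{\omega_2}$ have different principal parts at infinity. So the two equations $\mathcal P=\Lambda(\omega_i)+Q_{\omega_i}(m-\omega_i)$ can be solved for $m$. Thus $m$ continues meromorphically across $C_j$, and has no poles there since it is bounded. Then $\mathcal P$ and $\mathcal N$ continue as well.

Suppose that $|m|<1$ on an arc of $C_j$. Then $P_1,P_2$ are continuous up to the arc, and by \eqref{eq:Clark} they are constant on it. Hence $\mathcal P$ is an affine function of $m$, which is impossible because $\mathcal P$ has a pole at infinity. So $|m|=1$ on $\del\Sigma$, and $m$ is a finite branched covering of the unit disk.

Suppose that $m$ has degree at least two on $C_j$. For almost every $\omega$ we have $\mathcal P=\Lambda(\omega)$ at each point of $C_j$ where $m=\omega$. So there are two distinct branches $\eta_{(1)},\eta_{(2)}$ of $m^{-1}$ with $\mathcal P\circ\eta_{(1)}=\mathcal P\circ\eta_{(2)}$. Continue them along a path that avoids the critical values and brings $\eta_{(1)}$ near infinity. Then $\eta_{(2)}$ is also near infinity, where $\mathcal P$ is injective. This is a contradiction. Hence $m$ is bijective on each $C_j$, and Lemma~\ref{lem:model} applies.
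\end{proof}

\subsection{Proofs of the main results}
\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:R}]
Let $\chi^\epsilon(k)$ minimize
\[
\sum_{L\ge1}2^{-L}\min\Bigl\{1,\sup_{\|p\|\le L}\bigl|R^\epsilon[\Phi+\epsilon p]-\mathcal R_\Sigma(\chi-2\varpi(p))\bigr|\Bigr\}.
\]
Fix a sequence $\epsilon\downarrow0$. By Lemma~\ref{lem:flow}, it suffices to find a subsequence along which, for almost every $k$, every limit triple has $m\in\{m_\chi:\chi\in\mathbb T^n\}$. By a diagonal argument we may restrict $k$ to a compact set on which $\Phi$ has degree $d$.

Record the values of $(m^\epsilon,P^\epsilon_1,P^\epsilon_2)$ at a countable dense set of points $\zeta$, using zero when $\zeta\notin\Omega$. This gives measurable functions of $k$ with values in a compact metrizable product of disks. A subsequence generates a Young measure $\mathbb P_k$ \cite{Valadier}. For almost every $k$, the support of $\mathbb P_k$ consists of limit points. Also, the distance to the support tends to zero in measure. After passing to a further subsequence, the support is therefore exactly the set of limit triples, for almost every $k$.

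By Lemma~\ref{lem:crossing}, for almost every $k$,
\[
\int\mathcal J(\zeta,\zeta')\,\dd\mathbb P_k=\operatorname{Jac}(f(\zeta)-f(\zeta')).
\]
This holds first for pairs from the dense set, and then by continuity for all $\zeta,\zeta'\in\Omega$. By Theorem~\ref{thm:Whitham}, $\nabla_k\im(f(\zeta)-f(\zeta'))$ tends uniformly to zero as $\zeta,\zeta'$ approach the same circle $C_j$, while $\nabla_k\re f$ stays bounded. So the Jacobian tends to zero. Since $\mathcal J\ge0$, \eqref{eq:vanish} holds $\mathbb P_k$-almost surely along some sequence $\delta\downarrow0$. By Lemma~\ref{lem:rigid}, $m\in\{m_\chi\}$ almost surely. The set $\{m_\chi\}$ is compact, so this holds on the whole support.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lens}]
Call a solution of $\ii q_t+\epsilon(q_{xx}-q_{yy})=0$ \emph{free}. In our normalization, \cite[Theorems 1.4 and 1.6]{NRT} say the following. As $t\to\pm\infty$, an $L^2$ solution of \eqref{eq:DSII} is asymptotic in $L^2$ to the free solution $q_{\mathrm f}$ for which
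\[
\frac1{\pi\epsilon}\int_{\C}\ee^{-2\ii\im(k\zeta)/\epsilon}q_{\mathrm f}(\zeta,0)\,\dd^2\zeta
\]
is the reflection coefficient of the initial data of the nonlinear solution.

Fix $t\neq0$ and write $z=x+\ii y$. The pseudoconformal transformation (see \cite{Ozawa})
\[
\tilde q(z,s):=\frac{\ee^{\ii\re(z^2)/(4\epsilon(t+s))}}{1+s/t}\,q\left(\frac z{1+s/t},\frac s{1+s/t}\right),\qquad s/t\ge0,
\]
preserves \eqref{eq:DSII}, the free equation and the $L^2$ norm. Let $q_{\mathrm f}$ be the free solution that equals $q^\epsilon$ at time $t$. Then $\tilde q^\epsilon-\tilde q_{\mathrm f}\to0$ in $L^2$ as $s/t\to\infty$. Apply the quoted result to $\tilde q^\epsilon$ with $k=\ii z/(4t)$, and multiply by $\ee^{\ii\re(z^2)/(4\epsilon t)}$. This gives
\[
R^\epsilon[\Phi_\bs]=\frac1{\pi\epsilon}\int_\C\ee^{\ii\re((\zeta-z)^2)/(4\epsilon t)}q_{\mathrm f}(\zeta,0)\,\dd^2\zeta.
\]
By the formula for the free propagator, the right side is $4|t|q_{\mathrm f}(z,t)=4|t|q^\epsilon(\bs)$.
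\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Up to an additive constant, $\Phi_\bs=\zeta^2/(8\ii t)+k\zeta$ with $k=\ii(x+\ii y)/(4t)$. The constant multiplies $R^\epsilon$ by a unimodular factor, which we absorb by shifting all the phases $\chi_j$ equally. Also $\Phi_{\bs+\epsilon\xi}=\Phi_\bs+\epsilon(\xi\cdot\nabla_\bs\Phi_\bs+O(\epsilon))$. The result now follows from \eqref{eq:lens} and Theorem~\ref{thm:R}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
The statements for $n\le1$ follow from the explicit values of $\mathcal R_\Sigma$. By Lemma~\ref{lem:uniform}(a), $q^\epsilon$ is locally bounded uniformly in $\epsilon$. Hence replacing $h(q^\epsilon)$ by its average over disks of radius $L\epsilon$ does not change its weak limits. Let first $\epsilon\to0$ and then $L\to\infty$. By Theorem~\ref{thm:main} and Weyl's equidistribution theorem, which is uniform in the initial phase, this average tends to the mean over $\mathbb T^n$. Dominated convergence completes the proof.
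\end{proof}

\end{document}
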